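# The most exciting game with arbitrary marginals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Backhoff-Veraguas and Beiglböck found the martingale of least specific relative entropy from a point to a Bernoulli law. Backhoff, Wang and Zhang extended this to laws on the vertices of a simplex. We solve the problem for arbitrary initial and terminal laws with finite second moments, in every dimension. We give a necessary and sufficient condition for the value to be finite. In that case the optimizer exists, is unique, and is a diffusion with smooth coefficients given by a parabolic Monge–Ampère equation. We also prove that it is the scaling limit of the discrete-time martingales of maximal Shannon entropy.

## 1. Introduction

Call $M=(M_t)_{t\in[0,1]}$ *admissible* if it is a continuous square-integrable $\mathbb R^d$-valued martingale, on any filtered probability space, with $d\langle M\rangle_t=\Sigma_t\,dt$. As in [2], we take Gantert's specific relative entropy [8] with respect to Brownian motion in its integral form
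$$h(M)=\tfrac12E\int_0^1(\operatorname{tr}\Sigma_t-\log\det\Sigma_t-d)\,dt .$$
Thus $h(M)=\frac12(E|M_1|^2-E|M_0|^2-d)-S(M)$, where
$$S(M)=\tfrac12E\int_0^1\log\det\Sigma_t\,dt\in[-\infty,\infty).$$
Throughout, $\mu\le_c\nu$ are laws on $\mathbb R^d$ with finite second moments, in convex order. We study the problem
$$\text{minimize } h(M)\text{ over admissible } M \text{ with } M_0\sim\mu,\ M_1\sim\nu. \tag{P}$$

### Previous results

The problem originates in a question of Aldous [1].

- Backhoff-Veraguas and Beiglböck [2] solved (P) for $d=1$, $\mu=\delta_{x_0}$ and $\nu$ carried by $\{0,1\}$. The optimizer is $dM_t=\frac{\sin(\pi M_t)}{\pi\sqrt{1-t}}dB_t$. They motivate (P) by discrete-time entropy maximization, but do not prove convergence.
- Backhoff, Wang and Zhang [4] solved (P) for $\mu=\delta_{x_0}$ and $\nu$ carried by the $d+1$ vertices of a simplex. There $\Sigma_t=\frac{2}{1-t}D^2g(M_t)^{-1}$, where $g=\log\det(\frac12D^2g)$ and $g=\infty$ on the boundary. This is the most general solution of (P) that I know of.
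- Guo, Howison, Possamaï and Reisinger [9] treat a different one-dimensional problem, in which the game may end early.

In [2] and [4], the terminal law is determined by its support and mean, so no Lagrange multiplier is needed and the variables separate. This fails already for three points on a line.

The general existence theory for continuous-time martingale transport [11, 14] uses costs that are superlinear in $\Sigma$, which $h$ is not. Buet-Golfouse, Després, Ren and Zhang [7] obtain existence and duality for a different, superlinear entropy. Benamou, Chazareix, Hoffmann, Loeper and Vialard [6] prove convergence of the values of time-discretized problems. They assume two-sided bounds on $\Sigma$, soft marginal constraints and an additional moment constraint.

### New results

We write $\le_c$ also for random variables. Put
$$G=\sup\{S(M): M\text{ admissible},\ M_0\sim\mu,\ M_1\le_c\nu\}. \tag{1}$$
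For a law $\rho$ with barycenter $\bar\rho$, define its centered zonoid and the logarithm of its volume:
$$Z(\rho)=\Big\{\int f(y)(y-\bar\rho)\,\rho(dy):|f|\le1\Big\},\qquad z(\rho)=\log\operatorname{vol}Z(\rho).$$
The set $Z(\rho)$ is compact, convex and symmetric, with support function $\theta\mapsto\int|\theta\cdot(y-\bar\rho)|\,d\rho$. Hence it increases with the convex order, and $z(\rho)=-\infty$ exactly when $\rho$ is carried by a hyperplane. Constants $C_d$ depend only on $d$.

**Theorem 1 (finiteness, existence, uniqueness).**

(a) The numbers $G$ and $\sup_\pi\int z(\pi_x)\,\mu(dx)$ are both $-\infty$ or differ by at most $C_d$. Here $\pi=\mu(dx)\pi_x(dy)$ ranges over the martingale couplings of $\mu$ and $\nu$. In particular, if $\mu$ is a point mass, then $G>-\infty$ if and only if $\nu$ is not carried by a hyperplane.

(b) If $G>-\infty$, then (1) has a maximizer $M$, unique in law, and $M_1\sim\nu$.

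Consequently (P) has finite value if and only if $G>-\infty$, and then $M$ is its unique solution.

A *potential* on an open set $\Omega\subset\mathbb R^d$ is a function $u\in C([0,1]\times\Omega)$ that is smooth on $(0,1]\times\Omega$ and satisfies there
$$D^2u>0,\qquad \partial_\tau u=\tfrac12\log\det D^2u. \tag{2}$$

**Theorem 2 (structure).**

(a) Let $G>-\infty$. There are a countable disjoint union $\Omega$ of open convex sets and a potential $u$ on $\Omega$ such that the optimizer stays in $\Omega$ for $t<1$ and is the pathwise unique solution of
$$dM_t=D^2u(1-t,M_t)^{-1/2}\,dB_t,\qquad M_0\sim\mu. \tag{3}$$
For $\tau>0$, the restriction of $u(\tau,\cdot)$ to each component tends to $+\infty$ at the boundary of that component. If $\mu$ is a point mass, then $\Omega$ is the interior of the convex hull of $\operatorname{supp}\nu$.

(b) Conversely, let $u$ be a potential on an open convex set $\Omega$. Let $M$ be an admissible solution of (3) that starts at a point and stays in $\Omega$ for $t<1$. Then $M$ solves (P) for its own marginals.

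Let $\mathcal X_n$ be the set of discrete martingales $X=(X_0,\dots,X_{n+1})$ with $X_0\sim\mu$ and $X_{n+1}\sim\nu$. Write $\operatorname{Ent}$ for differential Shannon entropy, equal to $-\infty$ when there is no density. The normalized entropy of the intermediate values is
$$H_n(X)=\frac1n\operatorname{Ent}(X_1,\dots,X_n\mid X_0)-\frac d2\log\frac{2\pi e}{n}.$$

**Theorem 3 (scaling limit).** We have $H_n\le G$ on $\mathcal X_n$ for every $n$, and $\sup_{\mathcal X_n}H_n\to G$. If $G>-\infty$ and $X^n\in\mathcal X_n$ satisfy $H_n(X^n)\to G$, then $X^n$ can be coupled with the optimizer $M$ so that
$$E\max_{k\le n+1}|X^n_k-M_{k/(n+1)}|^2\to0 .$$

Theorems 1 and 2 remove the restrictions on the marginals in [2] and [4]. To my knowledge, Theorem 3 is new even for the two-player game. It concerns a discretization with continuous state space, as in [2, Section 2], and not Aldous's lattice model. Section 7 recovers the theorem of [2] and gives an explicit optimizer for games with integer scores.

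The relaxed problem (1) is a strictly concave problem in a Hilbert space. The main difficulties are to show that its solution uses up all of $\nu$, and that it is smooth. Both are handled with the zonoid estimates of Section 2.

We use three standard facts without comment.

- Convex order can be tested on convex Lipschitz functions. So $\{\xi:\xi\le_c\nu\}$ is closed and convex in $L^2$.
- By Strassen's theorem, a martingale whose last value is $\le_c\nu$ can be prolonged by one step to end with law $\nu$.
- Under regular conditional probabilities given the past, an admissible martingale remains a martingale with the same $\Sigma$.

## 2. Zonoid estimates

Let $W$ be a $d$-dimensional Brownian motion and $\Phi$ the normal distribution function. Define
$$R^i_t=2\Phi\big(W^i_t/\sqrt{2-t}\big)-1,\qquad t\in[0,1].$$
Then $R$ is admissible, starts at $0$ and stays in $[-1,1]^d$. Its coordinates have volatility $2\Phi'(W^i_t/\sqrt{2-t})/\sqrt{2-t}$, so $S(R)$ is finite. We always take $R$ independent of everything else.

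**Lemma 4.** Let $N$ be admissible with $N_0$ deterministic.

(a) For every invertible matrix $\Theta$ with rows $\theta_i$,
$$S(N)\le\sum_i\log E|\theta_i\cdot(N_1-N_0)|-\log|\det\Theta|+C_d.$$

(b) $S(N)\le z(\operatorname{Law}N_1)+C_d$.

(c) There is a Borel matrix-valued map $\rho\mapsto A(\rho)$ with
$$z(\rho)-C_d\le\log|\det A(\rho)|\le z(\rho)+C_d,$$
such that $\bar\rho+A(\rho)\eta\le_c\rho$ for every centered random vector $\eta$ in $[-1,1]^d$.

(d) If $Z(\alpha)\subset Z(\beta)$, $z(\alpha)>-\infty$ and $z(\beta)\le z(\alpha)+c$, then $Z(\beta)\subset d\,d!\,e^cZ(\alpha)$.

*Proof.* (a) Put $L=\theta_i\cdot(N-N_0)$ and $m=E|L_1|$. Doob's inequality $P(\sup|L|>\lambda)\le m/\lambda$ gives $E\sup|L|^{1/2}\le2\sqrt m$. By the Jensen and Burkholder–Davis–Gundy inequalities,
$$\tfrac12E\int_0^1\log(\theta_i\cdot\Sigma_t\theta_i)\,dt\le2\log E\langle L\rangle_1^{1/4}\le\log m+C.$$
Sum over $i$ and apply Hadamard's inequality to $\Theta\Sigma_t\Theta^\top$.

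For the other parts, choose $v_1,\dots,v_d\in Z(\rho)$ so that the matrix $V=V(\rho)$ with these columns has maximal $|\det V|$. Since $Z(\rho)$ depends continuously on $\rho$ in the Wasserstein metric, the choice can be made Borel. If $z(\rho)>-\infty$, Cramer's rule gives
$$\operatorname{conv}\{\pm v_i\}\subset Z(\rho)\subset V[-1,1]^d.$$
Hence in all cases
$$\frac{2^d}{d!}|\det V|\le\operatorname{vol}Z(\rho)\le2^d|\det V|. \tag{4}$$

(b) If $\rho=\operatorname{Law}N_1$ is carried by a hyperplane, then $S(N)=-\infty$. Otherwise apply (a) with $\Theta=V^{-1}$. The inclusion $Z(\rho)\subset V[-1,1]^d$ says that $E|\theta_i\cdot(N_1-N_0)|\le1$. Conclude by (4).

(c) Take $A=V/(2d)$. Write $v_i=E[f_i(Y)(Y-\bar\rho)]$ with $Y\sim\rho$ and $|f_i|\le1$. Let $\epsilon_i$ be a random sign with
$$E[\epsilon_i\mid Y]=\tfrac12\big(f_i(Y)-Ef_i(Y)\big).$$
This sign is fair, and $E[Y\mid\epsilon_i]=\bar\rho+\epsilon_iv_i/2$. Since $\eta_i\le_c\epsilon_i$, we get $\bar\rho+\eta_iv_i/2\le_c\rho$. Average over $i$.

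(d) Let $y=V(\alpha)a\in Z(\beta)$. Replacing the $i$th column of $V(\alpha)$ by $y$ shows that $|a_i|\,|\det V(\alpha)|\le|\det V(\beta)|$. By (4), $|a_i|\le d!\,e^c$. Finally, $y\in(\sum_i|a_i|)Z(\alpha)$. ∎

## 3. Proof of Theorem 1

**Finiteness.** We have $z(\rho)\le C_d+\frac d2\log\int|y-\bar\rho|^2d\rho$, so the positive parts of all integrands below are integrable.

Let $N$ compete in (1). Prolong it to $Y\sim\nu$ and put $\pi=\operatorname{Law}(N_0,Y)$. Lemma 4(b), applied conditionally on $N_0$, gives $S(N)\le\int z(\pi_x)\,d\mu+C_d$.

Conversely, given $\pi$ and $X_0\sim\mu$, the martingale $X_0+A(\pi_{X_0})R$ competes in (1). By Lemma 4(c), its value is at least $\int z(\pi_x)\,d\mu-C_d$. This proves (a).

**The relaxed problem.** Fix $X_0\sim\mu$ and an independent Brownian motion $B$, and let $(\mathcal F_t)$ be their augmented filtration. Let $\mathbb H$ be the Hilbert space of predictable symmetric-matrix-valued processes in $L^2(dt\otimes P)$, and $\mathbb H_+$ the cone of positive semidefinite ones. For $\sigma\in\mathbb H_+$ put
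$$M^\sigma=X_0+\int_0^\cdot\sigma\,dB,\qquad S(\sigma)=S(M^\sigma)=E\int_0^1\log\det\sigma_t\,dt.$$
Concavity in the symmetric square root $\sigma$ is also used in [4, Section 3].

Assume $G>-\infty$. The set $\mathcal K=\{\sigma\in\mathbb H_+:M_1^\sigma\le_c\nu\}$ is closed and convex, and its elements satisfy
$$\|\sigma\|^2\le\int|y|^2d\nu-\int|x|^2d\mu. \tag{5}$$
So $\mathcal K$ is weakly compact. The functional $S$ is concave, and strictly concave where finite. It is upper semicontinuous in norm, by Fatou's lemma applied to $\operatorname{tr}\sigma-\log\det\sigma\ge0$. Hence it is weakly upper semicontinuous.

Let $N$ be any competitor in (1) with $S(N)>-\infty$, and put $\varsigma=\Sigma^{1/2}$. Then $B'=\int\varsigma^{-1}dN$ is a Brownian motion independent of $N_0$. Let $\hat\varsigma$ be the conditional expectation of $\varsigma$, under $dt\otimes P$, given the predictable $\sigma$-field of $(N_0,B')$. Martingale representation and Itô's isometry give
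$$E[N_1\mid N_0,B']=N_0+\int_0^1\hat\varsigma\,dB'.$$
Identifying $(N_0,B')$ with $(X_0,B)$, we get $\hat\varsigma\in\mathcal K$. By Jensen's inequality $S(\hat\varsigma)\ge S(N)$, with equality only if $\hat\varsigma=\varsigma$.

It follows that $S$ has a unique maximizer $\sigma$ on $\mathcal K$, that $S(\sigma)=G$, and that every maximizer in (1) has the law of $M:=M^\sigma$.

**The constraint is saturated.** Take $Y\sim\nu$ with $E[Y\mid\mathcal F_1]=M_1$. For $s<1$ let
$$\alpha_s=\operatorname{Law}(M_1\mid\mathcal F_s),\qquad\beta_s=\operatorname{Law}(Y\mid\mathcal F_s).$$
Both have barycenter $M_s$, and $\alpha_s\le_c\beta_s$. Conditionally on $\mathcal F_s$, the martingale $(M_{s+(1-s)t})_{t\in[0,1]}$ has $S$-value
$$q_s=\frac1{1-s}E\Big[\int_s^1\log\det\sigma_t\,dt\,\Big|\,\mathcal F_s\Big]+\frac d2\log(1-s).$$
This is integrable. By Lemma 4(b), $q_s\le z(\alpha_s)+C_d$. In particular $z(\alpha_s)>-\infty$ a.s.

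On any event in $\mathcal F_s$ we may replace $M$ after time $s$ by $M_s+A(\beta_s)R_{(t-s)/(1-s)}$. The conditional terminal law remains $\le_c\beta_s$, so the new martingale competes in (1). Optimality therefore gives, a.s.,
$$q_s\ge\log|\det A(\beta_s)|+S(R)\ge z(\beta_s)-C_d.$$
Hence $z(\beta_s)\le z(\alpha_s)+C_d$, and Lemma 4(d) yields $Z(\beta_s)\subset C_dZ(\alpha_s)$. Compare support functions and take expectations:
$$E|\theta\cdot(Y-M_s)|\le C_d\,E|\theta\cdot(M_1-M_s)|\qquad(\theta\in\mathbb R^d).$$
The constant does not depend on $s$. Letting $s\uparrow1$ gives $Y=M_1$, so $M_1\sim\nu$. ∎

**Corollary 5.** If $\sigma^n\in\mathcal K$ and $S(\sigma^n)\to G>-\infty$, then $\sigma^n\to\sigma$ in the norm of $\mathbb H$.

*Proof.* Every weak limit point is a maximizer, so $\sigma^n\to\sigma$ weakly. Since $M_1\sim\nu$, the process $\sigma$ attains equality in (5). Thus $\|\sigma^n\|\le\|\sigma\|$, and the convergence is strong. ∎

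## 4. Approximate dual potentials

In Sections 4–6 we assume $G>-\infty$. Let $\Psi$ be the set of smooth $\psi:\mathbb R^d\to\mathbb R$ with $\lambda I\le D^2\psi\le\Lambda I$ for some $0<\lambda\le\Lambda$. We use the following theorem of Huang [10, Theorem 1.2], with time rescaled.

> For $\psi\in\Psi$, equation (2) has a solution $u\in C([0,\infty)\times\mathbb R^d)$, smooth for $\tau>0$, with $u(0,\cdot)=\psi$ and $\lambda I\le D^2u\le\Lambda I$.

For any solution $u$ of (2), put
$$w=u-\kappa(\tau),\qquad\kappa(\tau)=\tfrac d2(\tau\log\tau-\tau).$$
For matrices $\Sigma\ge0$ and $\Gamma>0$, let
$$\mathcal D(\Sigma,\Gamma)=\tfrac12\big(\operatorname{tr}(\Sigma\Gamma)-\log\det(\Sigma\Gamma)-d\big)\ge0.$$
It vanishes only when $\Sigma=\Gamma^{-1}$.

Let $N$ be admissible with $S(N)>-\infty$. By Itô's formula and (2), the drift of $u(\tau(1-t),N_t)$ is
$$\tau\,\mathcal D(\Sigma_t/\tau,D^2u)+\tfrac\tau2\log\det\Sigma_t-\kappa(\tau). \tag{6}$$
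For $\psi\in\Psi$, both $\partial_\tau u$ and $D^2u$ are bounded. Hence $|\nabla u|\le C(1+|x|)$ for bounded $\tau$, and the stochastic integral is a true martingale. We obtain
$$E\psi(N_1)-\tau S(N)-Ew(\tau,N_0)=\tau E\int_0^1\mathcal D\big(\Sigma_t/\tau,\,D^2u(\tau(1-t),N_t)\big)dt. \tag{7}$$
The right side vanishes for the strong solution of $dN=\sqrt\tau\,(D^2u)^{-1/2}dB$, whose coefficient is bounded and smooth for $t<1$. Therefore
$$w(\tau,x)=\min\{E\psi(N_1)-\tau S(N):N\text{ admissible},\ N_0=x\}. \tag{8}$$
In particular, $w$ is concave in $\tau$.

**Lemma 6.** There are $\psi_n\in\Psi$ whose solutions $u_n$ and $w_n=u_n-\kappa$ satisfy
$$\varepsilon_n:=\int\psi_n\,d\nu-G-\int w_n(1,\cdot)\,d\mu=E\int_0^1\mathcal D\big(\Sigma_t,D^2u_n(1-t,M_t)\big)dt\to0. \tag{9}$$
If $\mu=\delta_0$ and $\Omega=\operatorname{int}\operatorname{conv}\operatorname{supp}\nu$, we can also arrange that $\psi_n\ge n\operatorname{dist}(\cdot,\Omega)$ and $\psi_n(0)\le1$.

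*Proof.* The equality in (9) is (7) for the optimizer $M$. For $\varsigma\in\mathbb H_+$ and convex Lipschitz $\varphi$, put
$$L(\varsigma,\varphi)=S(\varsigma)-\tfrac1nE|M_1^\varsigma|^2+\int\varphi\,d\nu-E\varphi(M_1^\varsigma),\qquad c=G+\tfrac1n.$$
The sets $\{L(\cdot,\varphi)\ge c\}$ are closed and convex. The one with $\varphi=0$ is bounded, hence weakly compact.

Their intersection is empty. Indeed, $\varphi=0$ excludes every $\varsigma\in\mathcal K$. Any other $\varsigma$ is excluded by a large multiple of a function that violates the convex order. So finitely many of the sets, say those for $\varphi_1,\dots,\varphi_m$, already have empty intersection.

Separate $(c,\infty)^m$ from the convex set
$$\{y\in\mathbb R^m:\text{ for some }\varsigma,\ y_j\le L(\varsigma,\varphi_j)\text{ for all }j\}.$$
This gives a convex combination $\varphi$ of the $\varphi_j$ with $L(\cdot,\varphi)\le c$ on $\mathbb H_+$.

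If $\mu=\delta_0$, subtract an affine function so that $\varphi\ge0=\varphi(0)$, and then add $n\operatorname{dist}(\cdot,\Omega)$. Neither operation increases $L$.

Choose a symmetric mollification $\tilde\varphi$ with $\varphi\le\tilde\varphi\le\varphi+1/n$, and put $\psi_n=\tilde\varphi+|\cdot|^2/n\in\Psi$. Apply $L(\cdot,\varphi)\le c$ to the strong solution that attains (8) for $\tau=1$, started at $X_0$. This gives $\int w_n(1,\cdot)\,d\mu\ge\int\varphi\,d\nu-c$. Hence $\varepsilon_n\le\frac1n(2+\int|y|^2d\nu)$. ∎

## 5. Proof of Theorem 2(a) for a point mass

Translate so that $\mu=\delta_0$, and let $\Omega=\operatorname{int}\operatorname{conv}\operatorname{supp}\nu$.

For $s<1$, the law $\alpha_s$ of Section 3 is carried by $\overline\Omega$ and by no hyperplane. So its barycenter $M_s$ lies in $\Omega$ a.s. For every stopping time $T\le s$, it follows that $M_T=E[M_s\mid\mathcal F_T]\in\Omega$ a.s. Hence $M$ stays in $\Omega$ on $[0,1)$.

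Take $\psi_n$ from Lemma 6. We show that, after subtracting linear functions, a subsequence of $(u_n)$ converges smoothly. Below, $\tau\in(0,2]$, and the constants $c,C>0$ do not depend on $n$.

**Step 1: upper bounds.** Test (8) with $M/2$ and use (9):
$$\int\psi_n\,d\nu-G-\varepsilon_n=w_n(1,0)\le\tfrac12\int\psi_n\,d\nu+\tfrac12-G+d\log2.$$
Since $\psi_n\ge0$, this gives $\int\psi_n\,d\nu\le C$ and $w_n(1,0)\ge-C$.

By Jensen's inequality, the convex function $\sup_n\psi_n$ is finite at the barycenter of $\nu$ conditioned on any ball of positive mass. The closure of its domain therefore contains $\operatorname{supp}\nu$. So it is finite, and hence locally bounded, on $\Omega$.

Fix $r>0$ with $r[-1,1]^d\subset\Omega$. For $0<\lambda<1$, testing (8) with $\lambda y+(1-\lambda)rR$ gives
$$w_n(\tau,\lambda y)\le\lambda\psi_n(y)+C_\lambda\qquad(y\in\mathbb R^d). \tag{10}$$
Thus the $w_n$ are uniformly bounded above on $(0,2]\times K$ for each compact $K\subset\Omega$.

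**Step 2: coercivity.** By (8) and $\psi_n\ge0$, we have $w_n(\frac12,0)\ge\frac12w_n(1,0)\ge-C$. So the convex functions $w_n(\frac12,\cdot)$ and $w_n(1,\cdot)$ are uniformly bounded and uniformly Lipschitz on a small ball $U$ around $0$. By concavity in $\tau$,
$$\partial_\tau w_n(\tfrac12,x)\ge2\big(w_n(1,x)-w_n(\tfrac12,x)\big)\ge-C\qquad(x\in U).$$
By (2), $\det D^2w_n(\frac12,\cdot)\ge c$ on $U$.

The gradient image $\nabla w_n(\frac12,U)$ therefore has volume at least $c$ and lies in a fixed ball. Its convex hull contains a ball of some fixed radius $c$, with center $p_n$ satisfying $|p_n|\le C$. The inequality $w_n(\frac12,y)\ge p\cdot y-C$ holds for $p$ in the gradient image, and hence for $p$ in its convex hull. So
$$w_n(\tfrac12,y)\ge p_n\cdot y+c|y|-C.$$
By (10) with $\lambda=\frac12$, we get $\psi_n(y)\ge p_n\cdot y+c|y|-C$.

Average this with $\psi_n\ge n\operatorname{dist}(\cdot,\Omega)$, and then subtract $p_n\cdot y/2$ from $\psi_n$, $u_n$ and $w_n$. This preserves (2), (8), (9) and the local upper bounds. We now have
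$$\psi_n(y)\ge c\big(|y|+n\operatorname{dist}(y,\Omega)\big)-C. \tag{11}$$

**Step 3: growth at the boundary.** For $x\in\Omega$ put $\ell(x)=\min\{1,\operatorname{dist}(x,\mathbb R^d\setminus\Omega)\}$. Let $N$ be admissible with $N_0=x$, and put
$$m=1+E\big[|N_1|+n\operatorname{dist}(N_1,\Omega)\big]\ge1+|x|.$$
Every unit vector $\theta$ satisfies $E|\theta\cdot(N_1-x)|\le2m$.

If $\ell(x)<1$, let $\theta_1$ be the outer unit normal at a boundary point nearest to $x$. Then $\theta_1\cdot(y-x)\le\ell(x)+\operatorname{dist}(y,\Omega)$ for all $y$, so
$$E|\theta_1\cdot(N_1-x)|=2E\big(\theta_1\cdot(N_1-x)\big)_+\le2m\big(\ell(x)+1/n\big).$$
If $\ell(x)=1$, this bound holds for any unit vector $\theta_1$. Complete $\theta_1$ to an orthonormal basis. Lemma 4(a) gives
$$S(N)\le d\log m+\log\big(\ell(x)+1/n\big)+C.$$
By (11), $E\psi_n(N_1)\ge cm-C$. Inserting both bounds in (8),
$$w_n(\tau,x)\ge c|x|-\tau\log\big(\ell(x)+1/n\big)-C.$$

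The $w_n$ are now uniformly bounded on each $(0,2]\times K$. They are concave in $\tau$ and convex in $x$. So their first derivatives are uniformly bounded on compact subsets of $(0,2)\times\Omega$. Along a subsequence, $u_n\to u$ locally uniformly there, and
$$u(\tau,x)\ge c|x|+\tau\log\frac1{\ell(x)}-C. \tag{12}$$
By boundedness and concavity of $u-\kappa$ in $\tau$, the limit $u(0+,\cdot)$ exists. By convexity in $x$, it is locally uniform. So $u$ extends continuously to $\tau=0$.

**Step 4: second derivatives.** We use Pogorelov's classical argument with a cutoff in time. Fix $a\in(0,\frac12)$ and $b>0$. By (12), there is a compact $K\subset\Omega$ with $u\ge b+1$ on $[a,\frac32]\times(\Omega\setminus\operatorname{int}K)$.

Write $v=u_n$ and $\zeta=b-v$. For large $n$, we have $\zeta<0$ on $[a,\frac32]\times\partial K$. The functions $v$, $\nabla v$ and $v_\tau$ are bounded on $[a,\frac32]\times K$, uniformly in $n$. Maximize
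$$(\tau-a)\,\zeta_+\,v_{\xi\xi}\,e^{|\nabla v|^2/2} \tag{13}$$
over $[a,\frac32]\times K$ and unit vectors $\xi$.

A positive maximum is attained at a point with $\tau>a$, $x\in\operatorname{int}K$ and $\zeta>0$. Rotate so that $\xi=e_1$ and $D^2v$ is diagonal at this point. Let $\mathcal L=v^{ij}\partial_{ij}-2\partial_\tau$, where $(v^{ij})=(D^2v)^{-1}$. Differentiating (2) gives $\mathcal Lv_k=0$ and, at the point,
$$\mathcal Lv_{11}=\sum_{i,j}\frac{v_{1ij}^2}{v_{ii}v_{jj}},\qquad\mathcal L\tfrac12|\nabla v|^2=\sum_iv_{ii},\qquad\mathcal L\zeta=2v_\tau-d.$$

The logarithm $F$ of (13), with $\xi=e_1$, satisfies $\nabla F=0$ and $\mathcal LF\le0$ there. The first condition reads
$$\frac{v_{11i}}{v_{11}}=\frac{v_i}\zeta-v_iv_{ii}. \tag{14}$$
The second implies
$$0\ge v_{11}-\frac2{\tau-a}-\frac C\zeta-\sum_i\frac{v_i^2}{\zeta^2v_{ii}}+\Big[\frac1{v_{11}}\sum_{i,j}\frac{v_{1ij}^2}{v_{ii}v_{jj}}-\sum_i\frac{v_{11i}^2}{v_{11}^2v_{ii}}\Big].$$
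In the double sum, keep only the terms with $i=1$ or $j=1$. By (14), the bracket is then at least
$$\sum_{i>1}\frac{v_{11i}^2}{v_{11}^2v_{ii}}\ge\sum_{i>1}\Big(\frac{v_i^2}{\zeta^2v_{ii}}-\frac{2v_i^2}\zeta\Big).$$
Consequently
$$v_{11}\le\frac2{\tau-a}+\frac C\zeta+\frac C{\zeta^2v_{11}}.$$
For $Q=(\tau-a)\zeta v_{11}$ this gives $Q^2\le CQ+C$. So (13) is bounded uniformly in $n$.

Since $a$ and $b$ are arbitrary, $D^2u_n$ is locally uniformly bounded on $(0,\frac32)\times\Omega$. Also $\det D^2u_n=e^{2\partial_\tau u_n}$ is locally uniformly bounded away from zero. Thus the concave equation (2) is locally uniformly parabolic along the sequence. The interior Evans–Krylov and Schauder estimates [12, Chapters XIV and IV] give local uniform bounds on all derivatives. Hence $u_n\to u$ in $C^\infty_{\rm loc}$, and $u$ is a potential on $\Omega$.

**Step 5: identification.** Since $M_t\in\Omega$ for $t<1$, Fatou's lemma in (9) gives $\mathcal D(\Sigma_t,D^2u(1-t,M_t))=0$ a.e. This is (3). The coefficient is locally Lipschitz on $[0,1)\times\Omega$, which gives pathwise uniqueness. The boundary behavior is (12). ∎

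## 6. Proof of Theorem 2(a) in general

Write $\mathbb H=L^2(\mu;\mathbb H^0)$, where $\mathbb H^0$ is the corresponding space for $B$ alone. Accordingly write $\sigma=(\sigma^x)$, and put
$$M^x=x+\int_0^\cdot\sigma^x\,dB,\qquad\nu_x=\operatorname{Law}M^x_1.$$
The set
$$\Big\{(x,\varsigma)\in\mathbb R^d\times\mathbb H^0_+:\ x+\int_0^1\varsigma\,dB\le_c\nu_x,\ S(\varsigma)>S(\sigma^x)\Big\}$$
is Borel. If its projection had positive $\mu$-measure, the Jankov–von Neumann selection theorem would give an element of $\mathcal K$ better than $\sigma$.

So for $\mu$-a.e. $x$, the martingale $M^x$ is the optimizer for $(\delta_x,\nu_x)$, with finite value. Section 5 gives it an open convex set $\Omega_x$ and a potential $u^x$. It remains to show that these fit together.

By (9), along a subsequence $D^2u_n(1-t,M_t)\to\Sigma_t^{-1}$ almost everywhere. Hence there is a single Borel function $\Gamma$ with $\Sigma_t^{-1}=\Gamma(t,M_t)$ a.e. For $\mu$-a.e. $x$ we then have
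$$\Gamma(t,M^x_t)=D^2u^x(1-t,M^x_t)\qquad dt\otimes P\text{-a.e.}$$

For $0<t<1$, the law of $M_t^x$ charges every subset of $\Omega_x$ of positive Lebesgue measure. Indeed, kill $M^x$ when it leaves a smooth domain that contains $x$ and is relatively compact in $\Omega_x$. On $[0,t]$ the killed diffusion has smooth, uniformly elliptic coefficients, so its transition density is strictly positive. Therefore
$$\Gamma(t,y)=D^2u^x(1-t,y)\quad\text{for Lebesgue-a.e. }(t,y)\in(0,1)\times\Omega_x.$$

Let $x,x'$ be two such starting points with $\Omega_x\cap\Omega_{x'}\ne\emptyset$. By continuity, $D^2u^x=D^2u^{x'}$ on $(0,1]\times(\Omega_x\cap\Omega_{x'})$. In particular, $u^x(1,\cdot)-u^{x'}(1,\cdot)$ is affine on the intersection.

If $\Omega_{x'}\not\subset\Omega_x$, some segment in $\Omega_{x'}$ runs through the intersection to a point of $\partial\Omega_x$. Along it, $u^x(1,\cdot)\to\infty$ while $u^{x'}(1,\cdot)$ stays bounded, a contradiction. By symmetry, $\Omega_x=\Omega_{x'}$.

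The open sets $\Omega_x$ are thus pairwise equal or disjoint, so there are countably many. Choosing one potential on each defines $\Omega$ and $u$ with the required properties. ∎

## 7. The converse, and examples

Theorem 2(b) follows from the next statement, applied to competitors $N$ with $N_1\sim M_1$.

**Proposition 7.** In the setting of Theorem 2(b), let $\psi:\overline\Omega\to(-\infty,\infty]$ be the lower semicontinuous convex extension of $u(0,\cdot)$. Then $E\psi(M_1)$ and $S(M)$ are finite, and
$$E\psi(M_1)-S(M)\le E\psi(N_1)-S(N)$$
for every admissible $N$ with $N_0=M_0$ and $N_1\in\overline\Omega$.

*Proof.* Assume $M_0=0$, so that $\psi(y)=\lim_{\lambda\uparrow1}u(0,\lambda y)$. Convexity and boundedness near $0$ give $u(\tau,y)\ge-C(1+|y|)$. The inequality $u(\tau,\lambda y)\le\lambda u(\tau,y)+(1-\lambda)u(\tau,0)$ gives
$$\liminf_{t\uparrow1}u(1-t,M_t)\ge\psi(M_1).$$
By (6), the process
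$$u(1-t,M_t)-\tfrac12\int_0^t(\log\det\Sigma_s+d)\,ds$$
is a local martingale on $[0,1)$. Since $\log\det\Sigma+d\le\operatorname{tr}\Sigma$, it is bounded below by an integrable random variable. Fatou's lemma gives
$$E\psi(M_1)-S(M)\le w(1,0). \tag{15}$$
Neither $E\psi(M_1)$ nor $-S(M)$ can be $-\infty$, so both are finite.

Fix $r>0$ with $r[-1,1]^d\subset\Omega$. For $y\in\overline\Omega$ and $0<\lambda<1$, the martingale $\lambda y+(1-\lambda)rR$ stays in a compact subset of $\Omega$. So (7) applies to it, and yields
$$u(\tau,\lambda y)\le\lambda\psi(y)+C_\lambda\qquad(0<\tau\le1).$$

Now let $N$ be a competitor. We may assume $E\psi(N_1)<\infty$ and $S(N)>-\infty$. The martingale $\lambda N$ stays in $\Omega$. Apply (6) to it with $\tau=1$, along localizing stopping times $T_j\uparrow1$ with $T_j<1$. The variables $u(1-T_j,\lambda N_{T_j})$ are bounded above by the uniformly integrable family $\lambda E[\psi(N_1)\mid\mathcal F_{T_j}]+C_\lambda$. Since $\mathcal D\ge0$, in the limit we get
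$$w(1,0)\le E\psi(\lambda N_1)-S(\lambda N)\le\lambda E\psi(N_1)+(1-\lambda)\psi(0)-S(N)-d\log\lambda.$$
Let $\lambda\uparrow1$ and combine with (15). ∎

**Two players.** On $(0,1)$, the function
$$u(\tau,x)=\kappa(\tau)-\tau\log\frac{\sin\pi x}\pi$$
is a potential, and (3) becomes $dM_t=\frac{\sin\pi M_t}{\pi\sqrt{1-t}}dB_t$. For $t<1$ the coefficient is Lipschitz and vanishes at $0$ and $1$, so $M$ stays in $(0,1)$. Being bounded, $M$ has finite quadratic variation, which forces $M_1\in\{0,1\}$. Theorems 1 and 2(b) thus give the main theorem of [2]. The optimizer of [4] corresponds to the potential $u=\kappa(\tau)+\tau g/2$.

**Integer scores.** For $c>0$ and $x_0\in\mathbb R$, consider
$$dM_t=\Big(\frac c{2\pi^2}\,\frac{\cosh(c(1-t))-\cos(2\pi M_t)}{\sinh(c(1-t))}\Big)^{1/2}dB_t,\qquad M_0=x_0.$$
*This martingale ends in $\mathbb Z$ and solves (P) for its own terminal law. For $c=2\pi^2$, it minimizes $h$ among all admissible martingales from $x_0$ that end in $\mathbb Z$.* As $c\downarrow0$, its coefficient tends on $(0,1)$ to that of the two-player game.

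To prove the claim, put $q=e^{-c\tau}$ and
$$u(\tau,x)=\frac{\pi^2x^2}c-\frac1c\sum_{m\ge1}\frac{q^m\cos2\pi mx}{m^2}+\frac12\int_0^\tau\log\Big(\frac{2\pi^2}c(1-e^{-2cs})\Big)ds.$$
Summing the differentiated series gives
$$u_{xx}=\frac{2\pi^2}c\,\frac{1-q^2}{1-2q\cos2\pi x+q^2}=e^{2u_\tau}.$$
So $u$ is a potential on $\mathbb R$, and the equation for $M$ is (3). The function $u_{xx}$ is a trigonometric analogue of the King–Rosenau solution of the logarithmic diffusion equation.

We have $u\ge\pi^2x^2/c-C$ and $\frac12(\log\Sigma+1)\le\pi^2\Sigma/(2c)+C$. So (6) and localization give $E\langle M\rangle_1<\infty$. Thus $M$ is admissible. Moreover $M_1\in\mathbb Z$, since otherwise $\Sigma_t$ would be of order $1/(1-t)$. Now apply Proposition 7, noting that for $c=2\pi^2$ we have $u(0,x)=x^2/2-1/12$ on $\mathbb Z$.

## 8. Proof of Theorem 3

### Upper bound and convergence

We interpolate each discrete step by a Bass martingale [3, 5].

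Let $\rho$ have finite second moment and finite entropy. Write $\gamma_s=N(0,sI)$, and let $\nabla\varphi$ be the Brenier map from $\gamma_{1/n}$ to $\rho$. McCann's Jacobian equation [13] states that $\gamma_{1/n}=(\rho\circ\nabla\varphi)\det D^2_{\rm ac}\varphi$ almost everywhere. Here measures are identified with their densities, and $D^2_{\rm ac}\varphi$ is the absolutely continuous part of the distributional Hessian. Hence
$$E\log\det D^2_{\rm ac}\varphi(B_{1/n})=\operatorname{Ent}(\rho)-\frac d2\log\frac{2\pi e}n. \tag{16}$$

For $0<t<1/n$, the martingale $E[\nabla\varphi(B_{1/n})\mid B_t]$ has the symmetric volatility matrix
$$\varsigma_t=(D^2\varphi*\gamma_{1/n-t})(B_t)\ge E\big[D^2_{\rm ac}\varphi(B_{1/n})\mid B_t\big].$$
By Jensen's inequality, $E\log\det\varsigma_t$ is at least the right side of (16).

Let $X\in\mathcal X_n$ with $H_n(X)>-\infty$. Apply this construction successively on the intervals $[k/n,(k+1)/n]$, $0\le k<n$. On each, take for $\rho$ the kernel $\operatorname{Law}(X_{k+1}\mid X_0,\dots,X_k)$, evaluated at the values already constructed. This is measurable, because the Brenier map depends continuously on $\rho$ as a map from the $2$-Wasserstein space to $L^2(\gamma_{1/n})$.

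We obtain $\varsigma\in\mathcal K$ with $(M^\varsigma_{k/n})_{k\le n}\sim(X_k)_{k\le n}$. The chain rule for entropy gives
$$H_n(X)\le S(\varsigma)\le G.$$

If $H_n(X^n)\to G>-\infty$, the corresponding $\varsigma^n$ converge to $\sigma$ by Corollary 5. Doob's inequality gives $E\sup_t|M^{\varsigma^n}_t-M_t|^2\to0$. For the last step,
$$E|X^n_{n+1}-X^n_n|^2=\int|y|^2d\nu-E|X^n_n|^2\to0.$$
Since $M$ has continuous paths and $\sup_t|M_t|\in L^2$, the stated convergence follows.

### Lower bound

It remains to show that $\liminf_n\sup_{\mathcal X_n}H_n\ge G$ when $G>-\infty$. We sample $M$ and mix in a small independent noise that respects the convex order.

Let $U_1,U_2,\dots$ be independent, uniform on $[-1,1]^d$, and independent of $\mathcal F_1$. Define
$$\eta_0=0,\qquad\eta_{k+1}=\eta_k+n^{-1/2}J_kU_{k+1},\qquad J_k=\tfrac14\operatorname{diag}\big(1-(\eta^i_k)^2\big).$$
In each coordinate,
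$$1-\eta_{k+1}^2=(1-\eta_k^2)\Big(1-\frac{\eta_kU_{k+1}}{2\sqrt n}-\frac{(1-\eta_k^2)U_{k+1}^2}{16n}\Big).$$
The last factor is at least $7/16$. Its logarithm is a martingale difference of size $O(n^{-1/2})$ plus a term $O(1/n)$. So $\eta$ stays in $(-1,1)^d$, and $\log\det J_k$ is bounded in $L^2$, uniformly in $n$ and $k\le n$.

Let $\nu_x=\operatorname{Law}(M_1\mid M_0=x)$ and $A=A(\nu_{X_0})$. By Lemma 4(b) and (c), $\log|\det A|$ is integrable and $X_0+A\eta_n\le_c\nu$. Fix $\epsilon\in(0,1)$ and put
$$X_k=(1-\epsilon)M_{k/n}+\epsilon(X_0+A\eta_k),\qquad k\le n.$$
This is a martingale for $\mathcal G_k=\mathcal F_{k/n}\vee\sigma(U_1,\dots,U_k)$, and $X_n\le_c\nu$. So it prolongs to an element of $\mathcal X_n$.

For $t\in[k/n,(k+1)/n)$, let $\rho_{n,t}$ be the conditional law of $(1-\epsilon)\sqrt n\,(M_{(k+1)/n}-M_{k/n})$ given $\mathcal G_k$, and let $Q_{n,t}=\epsilon AJ_k$. Write $\mathsf U_Q$ for the uniform law on $Q[-1,1]^d$. The conditional law of $\sqrt n\,(X_{k+1}-X_k)$ given $\mathcal G_k$ is $\rho_{n,t}*\mathsf U_{Q_{n,t}}$. Call its entropy $e_n(t)$. Since conditioning decreases entropy,
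$$H_n(X)\ge E\int_0^1e_n(t)\,dt-\frac d2\log(2\pi e). \tag{17}$$

We need three facts. Convergence, tightness and integrability refer to $dt\otimes P$.

1. *The matrices $Q_{n,t}$ are tight in $GL_d$, and the negative parts of $e_n$ are uniformly integrable.* This follows from the bounds on $A$ and $J_k$, together with $e_n\ge\operatorname{Ent}(\mathsf U_{Q_{n,t}})\ge\log|\det Q_{n,t}|$.

2. *The laws $\rho_{n,t}$ converge in measure to $N(0,(1-\epsilon)^2\Sigma_t)$.* Let $\bar\sigma^n$ be the orthogonal projection of $\sigma$ onto the predictable step processes on the grid $\{k/n\}$. Then $\bar\sigma^n\to\sigma$ in $\mathbb H$, because bounded continuous adapted processes are dense. By Itô's isometry,
$$E\int_0^1W_2^2\Big(\rho_{n,t},\,N\big(0,(1-\epsilon)^2(\bar\sigma^n_t)^2\big)\Big)dt\le\|\sigma-\bar\sigma^n\|^2\to0.$$

3. *If $\rho_j$ converges weakly to a nondegenerate Gaussian $\gamma$, and $Q_j$ stays in a compact subset of $GL_d$, then $\liminf\operatorname{Ent}(\rho_j*\mathsf U_{Q_j})\ge\operatorname{Ent}(\gamma)$.* We may assume $Q_j\to Q$. The densities
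$$f_j(y)=\frac{\rho_j(y-Q_j[-1,1]^d)}{2^d|\det Q_j|}$$
are bounded by a constant $C$ and converge pointwise to the density of $\gamma*\mathsf U_Q$. Apply Fatou's lemma to $f_j\log(C/f_j)\ge0$, and use $\operatorname{Ent}(\gamma*\mathsf U_Q)\ge\operatorname{Ent}(\gamma)$.

The Gaussian in fact 2 has the integrable entropy
$$e_\infty(t)=\tfrac d2\log(2\pi e)+d\log(1-\epsilon)+\log\det\sigma_t.$$
The three facts show that $(e_\infty-e_n)_+\to0$ in measure, and then in $L^1$. By (17),
$$\liminf_n\,\sup_{\mathcal X_n}H_n\ge G+d\log(1-\epsilon).$$
Letting $\epsilon\downarrow0$ completes the proof. ∎
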